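\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bn{\mathbf{n}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}

\begin{document}

\title{Evolution of speeds in the deterministic thermostatted Lorentz gas:
the diffusion limit for all times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N\ge2$ particles in a planar periodic Lorentz gas with finite horizon,
driven by an electric field $E$ and coupled by a Gaussian thermostat. The dynamics
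is deterministic. We prove that as $E\to0$, on the time scale $|E|^{-2}$, the speeds
converge to a diffusion on the energy sphere. Convergence holds for all times, with
no cut-off at low speeds, and the diffusion relaxes to the table-independent
distribution predicted by Bonetto, Chernov, Korepanov and Lebowitz.

The limiting speeds reach zero, and the hyperbolicity of the billiard is lost when a
particle almost stops. The main step of the proof shows that the fluctuations of the
other particles, transmitted by the thermostat, restore it.
\end{abstract}

\section{Introduction}

When a mechanical system has slow variables and chaotic fast ones, the slow variables
are expected to obey a closed stochastic equation. Proofs of this for deterministic
dynamics generally need the fast motion to stay uniformly chaotic. That requirement
fails if one of the slow variables is a kinetic energy which can fall to zero.

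We consider such a system, a many-particle version of the Drude--Lorentz model.
Point particles move among fixed convex scatterers under a constant field $E$.
They interact only through a Gaussian thermostat, which fixes their total
kinetic energy.

For one particle the speed is constant, and the steady state and Ohm's law are well
understood~\cite{CELS,Ch08}. The many-particle system was simulated in~\cite{BDLR}.
Bonetto, Chernov, Korepanov and Lebowitz~\cite{BCKL1} argued that in a weak field
the speeds follow an autonomous diffusion, whose stationary law is explicit and does
not depend on the scatterers. In~\cite{BCKL2} they proved a diffusion limit with the
scatterers replaced by random collisions at a rate independent of the speed.
The deterministic system appears as Problem~8.10 in the survey~\cite{DeL}.
Its mean-field limit at fixed field is treated in~\cite{Cas}, where uniqueness
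requires a lower cut-off on the speeds.

The closest deterministic diffusion limits all avoid low speeds. In the work of
Chernov and Dolgopyat on the Galton board~\cite{CD2}, a large energy and a lid keep
the single particle fast. Dolgopyat and Liverani~\cite{DoL} couple smooth geodesic
flows in dimension at least three, where the limiting energies never vanish.

Here we prove the diffusion limit for the deterministic planar system, for all times
and for every finite horizon table. We then obtain the predicted stationary law as
the long time limit of the diffusion.

\begin{rmk}
A particle with speed of order $|E|^{1/2}$ moves along strongly curved arcs, and the
billiard cones are not preserved. Such episodes take a small fraction of the time,
but they cannot be ignored. A single one may turn an expanding direction into a
contracting one, after which the future of the particle need not be independent of
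its past. We show that for an expanding direction to stay lost, a weighted
displacement of the \emph{other} particles must repeatedly take a value fixed in
advance. This has small probability.
\end{rmk}

Several tools are borrowed. The Hamiltonian form of the equations is due to Dettmann
and Morriss~\cite{DM}. Invariant measures are used to stay away from singularities as
in~\cite{KS}, and cones are defined by quadratic forms as in~\cite{Lew,Woj}.
Combining shadowing with a martingale problem is the method of~\cite{Do,CD1}.
That noise prevents persistent tangencies is an idea familiar from random
dynamics~\cite{BXY}; here the noise is produced by the system itself.

Section~\ref{sec:MR} states the results. Section~\ref{sec:main} reduces the
convergence theorem to two lemmas. Section~\ref{sec:lin} describes the linearized
dynamics, and Sections~\ref{sec:comp} and~\ref{sec:low} prove the two lemmas.
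Section~\ref{sec:ness} discusses the steady state, and Appendix~\ref{sec:app}
treats the limiting diffusion.

\section{Model and Results}
\label{sec:MR}

Let $\cD$ be the two-dimensional torus with finitely many convex scatterers removed.
The scatterers have disjoint closures and smooth boundaries of positive curvature.
The horizon is finite: every straight line meets the interior of a scatterer.
The $N\ge2$ particles reflect specularly at $\partial\cD$, and between collisions
\begin{equation}\label{eq:model}
 \dot q_i=p_i,\qquad \dot p_i=E-\Bigl(\sum_j E\cdot p_j\Bigr)p_i,
 \qquad \sum_j|p_j|^2=1 .
\end{equation}
Other values of the energy reduce to this one by scaling. Let $E=\eps e$ with
$e=(1,0)$, and let $v_i=|p_i|$.

Denote by $F$ the collision map of one particle without field, by $\nu$ its smooth
invariant probability measure, and by $\bar\ell$ the mean free path. Let $\Delta$ be
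the displacement along $e$ during one flight. The diffusion constant
\[
 D=\frac1{2\bar\ell}\sum_{k\in\mathbb Z}\nu(\Delta\cdot\Delta\circ F^k)
\]
is finite and positive~\cite{CM}. The limit process is $v^0=u/|u|$, where
$u_j=X_j^{1/3}\ge0$ and
\begin{equation}\label{eq:X}
 dX_j=3\sqrt{2D|u|^3X_j}\,dW_j+6D|u|\,(|u|^2+u_j^2)\,dt,\qquad u(0)=v(0).
\end{equation}
Here the $W_j$ are independent standard Brownian motions. This equation has a unique
weak solution, defined for all times (Appendix~\ref{sec:app}).

Our main result is:

\begin{thm}\label{thm:main}
Let $(q(0),p(0))$ have a law which does not depend on $\eps$ and is absolutely
continuous with respect to Liouville measure on the energy surface. As $\eps\to0$,
the processes $v^\eps(t)=v(\eps^{-2}t)$ converge weakly to $v^0$ in
$C^0([0,\infty),\bR^N)$.
\end{thm}

\begin{rmk}
While all speeds are positive, It\^o's formula gives
\[
 dv^0_i=\sqrt{2D}\sum_j\frac{\delta_{ij}-v^0_iv^0_j}{\sqrt{v^0_j}}\,dW_j
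 +Dv^0_i\sum_j\Bigl(v^0_j-\frac1{v^0_j}\Bigr)dt .
\]
Up to the sign convention for the drift, this is the equation proposed
in~\cite{BCKL1}. Its solutions reach the faces $v_i=0$. Equation~\eqref{eq:X} says
that they are reflected there instantaneously.
\end{rmk}

\begin{thm}\label{thm:pi}
In the setting of Theorem~\ref{thm:main}, as first $\eps\to0$ and then $t\to\infty$,
the law of $v(\eps^{-2}t)$ converges weakly to
\[
 \pi(dv)=\frac1Z\Bigl(\sum_i v_i^3\Bigr)^{-\frac{2N-1}3}\prod_i v_i\;dS(v),
\]
where $dS$ is surface measure on the positive part of the unit sphere and $Z$ is a
normalization.
\end{thm}

Theorem~\ref{thm:pi} is deduced from Theorem~\ref{thm:main} in
Appendix~\ref{sec:app}.

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:main}

\subsection{Strategy}

We verify a martingale problem, so we need conditional expectations given a past of
length $\eps^{-2}$. Moving the initial point along expanding directions changes the
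future and leaves the past practically intact. This lets us replace the particles,
for a short time, by independent ones. When no particle is very slow, we do so for
all of them. When one is very slow, we do so only for the others. The randomness
available in this second regime is then used to recover the expanding direction
which the slow particle may have lost.

\subsection{Hamiltonian form}

Let $R>0$ solve $\dot R=(\sum_jE\cdot p_j)R$, put $w=Rp$, and change time by
$dt_{\rm new}=R\,dt_{\rm old}$. Until the end of Section~\ref{sec:low} we use the new
time. Then $R=|w|$, and
\begin{equation}\label{eq:ham}
 \dot q_i=w_i/|w|^2,\qquad \dot w_i=\eps e .
\end{equation}
The flow $\Phi^t$ on the points $x=(q,w)$ is reversible and preserves Lebesgue measure.

Write $w_i=u_i\omega_i$ with $\omega_i=(\cos\theta_i,\sin\theta_i)$, so that
$v_i=u_i/|u|$. Let $v_*=\min_iv_i$. Let $y_i=e\cdot q_i$, measured on the covering
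plane, let $Y=\sum_iy_i$, and let $\ell_i$ be the distance travelled by particle $i$.
Then
\begin{equation}\label{eq:polar}
 \dot\ell_i=\frac{u_i}{|u|^2},\qquad
 \dot u_i=\eps\cos\theta_i=\frac{\eps\dot y_i}{\dot\ell_i},\qquad
 \frac{d\theta_i}{d\ell_i}=-\eta_i\sin\theta_i,\qquad \eta_i=\frac{\eps}{v_i^2}.
\end{equation}
If $\eta_i$ is replaced by a constant $\eta$, the last equation describes the
one-particle system of~\cite{CELS} with unit speed and field $\eta$. We denote its
steady current along $e$ by $J(\eta)$. Ohm's law~\cite{CELS} states that
$J(\eta)=D\eta+o(\eta)$.

\subsection{Good trajectories}

Fix a large $L$ and put $t_{\max}=L\eps^{-2}$. Let $\bP$ be the normalized Lebesgue
measure on $\{|\log|w||\le L\}$. By invariance,
\begin{equation}\label{eq:apriori}
 \bP(x_t\in A)\le C\,\mathrm{Leb}(A)\qquad\text{for all }t .
\end{equation}
Likewise, the expected number of collisions per unit time with data in a given set is
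at most $C$ times the flux through that set. The flux has density
$|w_i\cdot\bn|/|w|^2$, where $\bn$ is the normal to the scatterer. In particular
$\Phi^t$ is defined almost everywhere for all $t$. We use these bounds only where
$|\log|w||\le L+1$.

We use the scales
\[
 \rho=\eps^\beta,\qquad \rho_0=\rho^{C_0+10},\qquad
 \Theta_r=r^{C_0}\eps^{-2},\qquad \Theta=\Theta_\rho,\qquad H=\rho_0\eps^{-2}.
\]
There are two regimes, each with a set $S$ of particles and a time scale $T$. In both
we require $|\log|w||\le L+1$.
\begin{itemize}
\item[(I$_r$)] All $v_i\ge r$, where $\rho_0/4\le r\le5\rho$. Here
 $S=\{1,\dots,N\}$ and $T=r^{-2}$.
\item[(II)] One particle, labelled $1$, has $v_1\le20\rho$, and the others have
 $v_j\ge1/(2L)$. Here $S=\{2,\dots,N\}$ and $T=\rho^{-1/1000}$.
\end{itemize}
Constants $C,c>0$ may depend on $\cD$, $N$ and $L$. We write $M$ for any quantity
$\eps^{-C}$. The constant $C_0$ is fixed in Section~\ref{sec:G3}, and a large constant
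$K$ appears below. The exponents in $M$ and in the powers $T^C$ depend neither on $K$
nor on $\beta$. We choose $\beta>0$ last, so small that each of the finitely many
powers $T^C$ which occur is less than $\eps^{-1/100}$. Times such as $T^2$ or
$\Theta/3$ are rounded to integers.

A trajectory is \emph{$\kappa$-regular} on a time interval if
\begin{itemize}
\item no particle is ever within $\kappa^2$ of a scatterer while
 $|w_i\cdot\bn|\le\kappa$;
\item at integer times all particles are at least $\kappa^2$ away from the
 scatterers, and at each collision so are all the other particles.
\end{itemize}
A trajectory violating the first condition spends time $\kappa$ in a set of measure
$O(\kappa^3)$. So regularity fails with probability $O(\kappa^2)$ per unit time.

A collision of particle $i$ is \emph{forbidden} if $v_i\le30\rho$ and
$|w_i\cdot\bn|\le\eps$, or if $u_i\le\eps^{1/3}$ and $|w_i\cdot\bn|\le\eps/\rho$.
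Forbidden collisions have flux $O(\rho\eps^2)$. In their absence, the collisions of a
particle with $v_i\le20\rho$ are at least $\rho^{-1/2}$ apart. Indeed, reaching
another scatterer takes time $c/\rho$. Since accelerations are $O(\eps)$, returning to
the same one within time $\rho^{-1/2}$ requires $u_i=O(\eps^{1/2})$ and
$|w_i\cdot\bn|=O(\eps\rho^{-1/2})$.

Let $P_0$ be the tangent $N$-plane spanned by the vectors $\partial/\partial\theta_i$,
and let $P_t=d\Phi^tP_0$. A trajectory is \emph{good up to the integer time $t$} if
on $[0,t]$:
\begin{itemize}
\item[(G1)] it is $\eps^3$-regular and has no forbidden collisions;
\item[(G2)] $v_*(0)\ge1/L$, $|\log|w||\le L$, and at each time at most one $v_i$ is
 below $1/L$;
\item[(G3)] for $r\in\{\rho_0,\rho,5\rho\}$, every crossing of $[r,2r]$ by $v_*$, in
 either direction, takes time at least $\Theta_r$;
\item[(G4)] at most $\rho_0^{3/2}\eps^{-2}$ integers $k$ have $v_*(k)\le5\rho_0$;
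\item[(G5)] at every integer $k$ with $v_*(k)\ge3\rho_0$, the plane $P_k$ lies in the
 unstable cone of regime I, defined in Section~\ref{sec:cones}.
\end{itemize}
Under (G1) and (G2), the map $\Phi^1$ and its inverse have $C^2$ norms at most $M$ on
balls of radius $M^{-1}$ around the points $x_k$.

Identify planes with orthogonal projections. Let $\cF_t$ be generated by the cubes of
a grid of mesh $\eps^K$ which contain the points $(x_k,P_k)$, $0\le k\le t$.
Averaging over translations, we can place the grid so that, outside an event of
probability $O(\eps^8)$, none of these points with $k\le t_{\max}$ is within
$\eps^{K+10}$ of a wall of the grid.

Let $G_t$ be the union of the atoms of $\cF_t$ which contain a trajectory good up to
time $t$. These events decrease with $t$. Trajectories in such an atom have the same
collision sequence, with collision data within $M\eps^K$ of each other. So they all
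satisfy (G1)--(G5) with slightly relaxed constants; for (G5) this uses the strict
inequality in Lemma~\ref{lem:cones}(a). We use this slack without comment, and we
make quantities $\cF_t$-measurable by evaluating them on one representative of each
atom.

\subsection{Two lemmas}

An atom of $\cF_t$ is \emph{admissible} for a regime if it contains a trajectory
satisfying one of the following:
\begin{itemize}
\item[(A1)] the regime is I$_r$ and holds on $[0,t]$, where the trajectory is
 $\eps^3$-regular;
\item[(A2)] the regime is I$_{\rho/2}$ or II and holds on $[t-\Theta,t]$, and the
 trajectory is good up to time $t\ge\Theta$.
\end{itemize}
By (G2) and (G3), an atom in $G_t$ is admissible for I$_{\rho/2}$ if
$v_*(t)\ge2.5\rho$, and for II if $v_*(t)\le4.5\rho$.

Fix a regime, and let $\cA_t$ be the union of the admissible atoms. Let $I_j(t)$ be
the time interval between the $T^3$-th collision of particle $j$ after time $t$ and
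its $T^3$-th collision after time $t+1$. These intervals, some of them empty, tile the
time axis. On $\cA_t$ we have $I_j(t)\subset[t,t+T^4]$ for $j\in S$. Let $\bar\eta_j$
be the value of $\eta_j(t)$ on the representative of the atom. For $i,j\in S$ put
\[
 Z_j(t)=\int_{I_j(t)}\bigl(dy_j-J(\bar\eta_j)\,d\ell_j\bigr),\qquad
 Z_{ij}(t)=\int_{I_j(t)}\bigl((y_i-y_i(t))\,dy_j-\delta_{ij}D\,d\ell_j\bigr).
\]
On $\cA_t$ we have $|Z_j|\le C$ and $|Z_{ij}|\le CT^4$.

\begin{lemma}\label{lem:avg}
For small $\eps$, all integers $t\le t_{\max}$ and all $i,j\in S$,
\[
 \bE\,1_{\cA_t}\bigl|\bE(Z_j(t)\mid\cF_t)\bigr|\le\eps^{1.1},\qquad
 \bE\,1_{\cA_t}\bigl|\bE(Z_{ij}(t)\mid\cF_t)\bigr|\le\eps^{0.5}.
\]
\end{lemma}

\begin{lemma}\label{lem:good}
With probability tending to one, for every $t\le t_{\max}$ such that {\rm(G2)} holds
on $[0,t]$, the trajectory is good up to time $t$.
\end{lemma}

Regular trajectories in one atom are close to each other. So on $\cA_t$ we may
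replace $Z_j(t)$ by
\begin{equation}\label{eq:Ztilde}
 \tilde Z_j(t)=\bE(Z_j(t)\mid\cF_{t+T^4})-\bE(Z_j(t)\mid\cF_t),
\end{equation}
with an error $O(\eps^{1.1})$ in $L^1$. The same holds for $Z_{ij}$, with error
$O(\eps^{0.5})$. Let $h_t$ be $\cF_t$-measurable, bounded by $T^C$, and zero outside
$\cA_t$. The martingale $k\mapsto\eps\sum_t\bE(h_t\tilde Z_j(t)\mid\cF_k)$ is within
$\eps T^C$ of $\eps\sum_{t<k}h_t\tilde Z_j(t)$. Hence, uniformly in $k\le t_{\max}$
and with errors tending to zero in $L^1$,
\begin{equation}\label{eq:sums}
 \eps\sum_{t<k}h_tZ_j(t)=\text{martingale}+o(1),\qquad
 \eps^2\sum_{t<k}h_tZ_{ij}(t)=o(1).
\end{equation}
For the second sum we used that the corresponding martingale has variance
$O(\eps^2T^C)$.

\subsection{Limiting behavior}

Stop all processes at $t_{\max}$ or at the first $t$ at which $G_t$ fails. Let $f(u)$
be smooth and such that, for some $u_0>0$ and each $j$, we have $\partial_jf=0$ when
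$u_j\le u_0$. With $\nabla_j=\dot\ell_j^{-1}\partial_j$, equation~\eqref{eq:polar} gives
\[
 df(u)=\eps\sum_j\nabla_jf\,dy_j .
\]
Let $\chi$ be a smooth function of $v_*/\rho$, equal to $0$ for $v_*\le3\rho$ and to
$1$ for $v_*\ge4\rho$. By (G2) it is smooth in $u$.

For $h=\chi\nabla_jf$ we use regime I$_{\rho/2}$. On $I_j(t)$,
\[
 h(u)=h(u(t))+\eps\sum_i\nabla_ih(u(t))\,(y_i-y_i(t))+O(\eps^2T^C).
\]
Where $h\neq0$, Ohm's law gives $J(\bar\eta_j)=\eps D/v_j^2+o(\eps)$. Summing over $t$
and using~\eqref{eq:sums}, we get
\[
 \eps\int h\,dy_j=\text{martingale}
 +\eps^2D\int\bigl(v_j^{-2}h+\nabla_jh\bigr)\,d\ell_j+o(1).
\]

For $h=(1-\chi)\nabla_jf$ we use regime II; note that $j\in S$ wherever $h\ne0$. On
$I_j(t)$ we have $h(u)=h(u(t))+O(\eps T^4/\rho)$. By~\eqref{eq:apriori}, the expected
number of integers $t$ with $v_*(t)\le5\rho$ is $O(\rho^2\eps^{-2})$. So
$\eps\int h\,dy_j$ is a martingale up to an error $O(\rho T^4)+o(1)=o(1)$.

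The same count lets us drop $\chi$ from the drift, because $\nabla_j\chi$ is bounded
where $\nabla_jf\ne0$. Therefore
\begin{equation}\label{eq:mp}
 f(u(t))-f(u(0))-\eps^2\int_0^t\cL f(u)\,ds=\text{martingale}+o(1),
\end{equation}
where
\[
 \cL f=D\sum_j\dot\ell_j\bigl(\nabla_j^2f+v_j^{-2}\nabla_jf\bigr)
 =D\sum_j\frac1{u_j}\,\partial_j\bigl(|u|^2\partial_jf\bigr).
\]

Give $(q,p)$ the initial law of Theorem~\ref{thm:main}, and take $R(0)$ independent
and uniform on $[1,2]$. By approximation in total variation, we may assume that $x_0$
has a continuous density supported in $\{v_*\ge1/L\}$. This density is within $o(1)$
of a bounded $\cF_0$-measurable function, so~\eqref{eq:mp} holds for this law too.

Our test functions form an algebra which is dense in the continuous functions on
compact sets, and $\cL f$ is bounded for each of them. Applying~\eqref{eq:mp} to $f$
and $f^2$, we see from Aldous's criterion that the stopped processes $u(\eps^{-2}t)$
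are tight. Their limit points are continuous. By Lemma~\ref{lem:good}, they solve the
martingale problem for these $f$ as long as the inequalities in (G2) hold strictly.
By~\eqref{eq:apriori}, they spend no time on the faces $u_j=0$.

In the variables $X_j=u_j^3$,
\[
 \cL=D\sum_j\Bigl(9|u|^2X_j\,\partial_{X_j}^2+6(|u|^2+u_j^2)\,\partial_{X_j}\Bigr).
\]
Let $\phi$ be smooth, constant near $0$, and equal to the identity on $[1,\infty)$.
Given a smooth function $f(X)$, replace each $X_j$ by $a\phi(X_j/a)$. This gives test
functions $f_a$ of the above kind, and $\cL f_a\to\cL f$ boundedly off the faces as
$a\to0$. So the limit points solve the martingale problem for all smooth functions of
$X$.

Returning to the original time multiplies $\cL$ by $|u|$, which gives the generator
of~\eqref{eq:X}. By Appendix~\ref{sec:app}, the solution is unique in law, and on a
bounded time interval it satisfies (G2) with probability tending to one as
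$L\to\infty$. The equation is homogeneous, so $u/|u|$ does not depend on $R(0)$.
This proves Theorem~\ref{thm:main}, given Lemmas~\ref{lem:avg} and~\ref{lem:good}.

\section{Linearized dynamics}
\label{sec:lin}

\subsection{Jacobi equations}

For a tangent vector $\zeta=(\delta q,\delta w)$, define $\xi_i,\tau_i,\varphi_i,\psi_i$
and $a_i$ by
\[
 \delta q_i=\xi_i\omega_i^\perp+\tau_i\dot q_i,\qquad
 \varphi_i=\delta\theta_i-\tau_i\dot\theta_i,\qquad \psi_i=u_i\varphi_i,\qquad
 a_i=\frac{w_i\cdot\delta w_i}{\eps|w|^2}-\delta y_i .
\]
The pair $\hat\zeta_i=(\xi_i,\varphi_i)$ is the variation of the path of particle $i$
as a curve, $\tau_i$ is a time shift, and $\eps a_i$ is a variation of energy. Note
that $\delta y_i=\tau_i\dot y_i-\xi_i\sin\theta_i$. Put
\[
 g=\eps^{-1}\delta\log|w|=\sum_j(a_j+\delta y_j).
\]
Between collisions, $\delta w$ is constant and
$\delta\dot q_i=\delta w_i/|w|^2-2\eps g\,\dot q_i$. Resolving these equations along
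$\omega_i$ and $\omega_i^\perp$ gives
\begin{equation}\label{eq:jac}
\begin{aligned}
 \dot\xi_i&=\dot\ell_i\varphi_i,\\
 \dot\psi_i&=\eps^2\sin\theta_i\,
   \bigl[v_i^{-2}(2a_i-3\xi_i\sin\theta_i)-2(g-\tau_i\dot Y)\bigr],\\
 \dot\tau_i&=\eps\,\bigl[v_i^{-2}(a_i-2\xi_i\sin\theta_i)-2(g-\tau_i\dot Y)\bigr],\\
 \dot a_i&=2\eps\,\bigl[g\,\dot y_i-(a_i+\delta y_i)\dot Y\bigr].
\end{aligned}
\end{equation}
Suppose that particle $i$ collides at angle $\phi$ to the normal, at a point of
curvature $\mathcal K$. Then
\begin{equation}\label{eq:coll}
 (\xi_i,\varphi_i)\mapsto-(\xi_i,\varphi_i+\cR\xi_i),\qquad
 \cR=\frac{2\mathcal K+O(\eta_i)}{\cos\phi},
\end{equation}
and the other variables in~\eqref{eq:jac} are continuous. The term $O(\eta_i)$ comes
from the curvatures of the two arcs and is smooth in the collision data. In Cartesian
terms, $|\delta q_i|$ is preserved, and $|\delta w_i|$ changes by at most
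\begin{equation}\label{eq:cart}
 C(v_i^2+\eps)\,|\delta q_i|/|w_i\cdot\bn| .
\end{equation}
The quantity $a_0=\sum_ia_i$ is conserved, and when it vanishes so is
$w\cdot\delta q=\sum_iv_i^2\tau_i$. Both vanish on $P_0$. Hence
\begin{equation}\label{eq:cons}
 \sum_ia_i=0,\qquad \sum_iv_i^2\tau_i=0\qquad\text{on }P_t .
\end{equation}

\subsection{Cones}
\label{sec:cones}

We collect the remaining components of $\zeta$ in a vector $z$. In regime I, let
$z=(\tau_i,a_i)_{i\le N}$. In regime II, assume that there are no forbidden collisions
and let
\[
 z=\bigl((\tau_j,a_j)_{j\in S},\ a_0,\ m\,\delta q_1,\ mT^5\delta w_1\bigr).
\]
The weight $m(t)\le1$ starts at $1$. At each collision of particle $1$ it is divided by
$2+CT^5(v_1^2+\eps)/|w_1\cdot\bn|$, and it then grows back to $1$ according to
$\dot m=T^{-5}m$. The recovery takes time less than $T^6$, so it is complete before
the next collision. Thus $\eps/m\le C\rho^2T^5\le T^{-5}$.

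Put $\|\zeta\|^2=\sum_{j\in S}|\hat\zeta_j|^2+|z|^2$. This norm is equivalent to the
Euclidean norm $|\zeta|$ up to a factor $M$. In regime II we have
$g=a_0+\sum_j\delta y_j$, so $|g|\le C\|\zeta\|/m$. By~\eqref{eq:jac}
and~\eqref{eq:cart}, in both regimes $|z|$ does not increase at collisions, and
between them
\[
 \tfrac{d}{dt}|z|^2\le CT^{-5}\|\zeta\|^2 .
\]

Let $\ell_{\min}$ and $\ell_{\max}$ be strict lower and upper bounds for the free
paths. For $j\in S$, let $d_j$ be the distance travelled since the last collision, or
since time $0$ if there was none. For a small constant $\mu>0$ put
\[
 Q_j=\xi_j\varphi_j-\mu(1+\ell_{\max}-d_j)\,\xi_j^2,\qquad
 \cQ=\sum_{j\in S}Q_j-|z|^2 .
\]
By~\eqref{eq:coll}, $Q_j$ does not decrease at collisions. Between them,
\begin{equation}\label{eq:Qj}
 \dot Q_j\ge c\,\dot\ell_j|\hat\zeta_j|^2-C|\xi_j|\,|\dot\psi_j|/u_j .
\end{equation}
Since $\dot\ell_j\gg T^{-1}$, it follows that
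\begin{equation}\label{eq:Q}
 \dot\cQ\ge2\gamma\cQ+\gamma\|\zeta\|^2\qquad
 \text{for every }\gamma\in[T^{-4},T^{-1}].
\end{equation}
The \emph{unstable cone} is $\{\cQ\ge0\}$. It contains planes of dimension $|S|$, and
in it $\|\zeta\|\le C\max_{j\in S}|\varphi_j|$. In regime I it does not depend on $r$,
and it contains $P_0$. Time reversal gives a form $\cQ^-$ and a \emph{stable cone}
$\{\cQ^-\ge0\}$, with the reversed properties.

Integrating~\eqref{eq:Q} over an interval $[s_0,s_1]$ spent in one regime, we get
\begin{equation}\label{eq:int}
\begin{aligned}
 \int_{s_0}^{s_1}e^{2\gamma(s_1-s)}\|\zeta\|^2ds&\le\frac C\gamma\|\zeta(s_1)\|^2
   &&\text{if }\cQ(\zeta(s_0))\ge0,\\
 \int_{s_0}^{s_1}e^{-2\gamma(s-s_0)}\|\zeta\|^2ds&\le\frac C\gamma\|\zeta(s_0)\|^2
   &&\text{if }\cQ(\zeta(s_1))\le0 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:cones}
Suppose that an $\eps^3$-regular trajectory stays in one regime between integer times
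$k<l$, and let $\gamma\in[T^{-4},T^{-1}]$.
\begin{itemize}
\item[(a)] If $\cQ(\zeta(k))\ge0$, then $\cQ(\zeta(l))\ge M^{-1}|\zeta(l)|^2$ and
 $|\zeta(k)|\le Me^{-\gamma(l-k)}|\zeta(l)|$.
\item[(b)] If $\cQ(\zeta(l))\le0$, then $\cQ(\zeta(k))\le-M^{-1}|\zeta(k)|^2$ and
 $|\zeta(l)|\le Me^{\gamma(l-k)}|\zeta(k)|$.
\item[(c)] If $V$ is an $|S|$-plane in the unstable cone at time $k$, then the map
 induced by $d\Phi^{l-k}$ on the quotient by $V$ has norm at most $Me^{\gamma(l-k)}$.
\end{itemize}
\end{lemma}

\begin{proof}
There are no collisions within time $c\eps^6$ of an integer. So~\eqref{eq:Q} gives
\[
 \cQ(\zeta(k+1))-e^{2\gamma}\cQ(\zeta(k))\ge M^{-1}\bigl(|\zeta(k)|^2+|\zeta(k+1)|^2\bigr).
\]
Together with $|\cQ|\le M|\zeta|^2$, this proves (a) and (b). For (c), pull back from
time $l$ the subspace $\{\varphi_j=0,\ j\in S\}$, on which $\cQ\le0$. By (b), the
result is a complement of $V$ which makes an angle at least $M^{-1}$ with it and is
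expanded by at most $Me^{\gamma(l-k)}$.
\end{proof}

\subsection{Control of the past}

For $k\le l$, let $B^-_{kl}$ be the norm of the inverse of $d\Phi^{l-k}|P_k$, and let
$B^+_{kl}$ be the norm of the map induced on the quotient by $P_k$. The product
$B_{kl}=B^-_{kl}B^+_{kl}$ bounds the derivative at $P_k$ of the action of
$d\Phi^{l-k}$ on $N$-planes. On an atom of type (A1), $P_k$ is always in the unstable
cone and $B_{kl}\le M$.

\begin{lemma}\label{lem:past}
On an atom of type {\rm(A2)}, we have $B^\pm_{kl}\le e^H$ for all $k\le l\le t$.
Moreover, for $t-\Theta/2\le k\le l\le t$:
\begin{itemize}
\item[(a)] $P_k$ contains an $|S|$-plane on which $\cQ\ge M^{-1}|\zeta|^2$;
\item[(b)] $P_k$ contains no nonzero vector of the stable cone;
\item[(c)] $B_{kl}\le Me^{2(l-k)/T^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Split $[0,t]$ into maximal runs of integer times with $v_*\ge4\rho_0$, and the
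remaining unit steps. On a run, use (G5) and Lemma~\ref{lem:cones} in regime
I$_{\rho_0}$ with $\gamma=\rho_0^8$. Each run and each remaining step costs a factor
$M$. By (G4),
\[
 \log B^\pm_{kl}\le C\rho_0^{3/2}\eps^{-2}\log(1/\eps)+\rho_0^8\,t_{\max}\le H .
\]

Note that $\Theta/T\ge c\rho^{-8}H$. Take any $|S|$-plane in the unstable cone at
time $t-\Theta$. By time $k$ its vectors have grown by at least $M^{-1}e^{\Theta/(2T)}$,
while their classes modulo $P$ have grown by at most $e^H$. So its image is within
$e^{-H}$ of a subspace of $P_k$, and Lemma~\ref{lem:cones}(a) gives (a).

A vector of $P_k$ in the stable cone would grow by more than $e^H$ when pulled back
to time $t-\Theta$. This proves (b).

Now take $\gamma=T^{-2}$. Part (a) and Lemma~\ref{lem:cones}(c) bound $B^+_{kl}$.
Part (b) and the reversed Lemma~\ref{lem:cones}(b) bound $B^-_{kl}$. This proves (c).
\end{proof}

\section{Comparison with independent particles}
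\label{sec:comp}

In this section we prove Lemma~\ref{lem:avg}. The outline is as follows.
\begin{itemize}
\item We deform the equations after time $t$ until the particles in $S$ follow
 independent paths.
\item We move the initial point at the same time, so that the trajectory changes very
 little and stays in its atom.
\item We show that this motion almost preserves measure.
\item We apply known mixing estimates to the independent paths.
\end{itemize}

\subsection{The deformation}

Fix an admissible atom of $\cF_t$ and put $t_1=t+T^2$, $t_2=t+T^4$. Let
$\iota\in\{1,2\}$. Put $\eta_j^*=0$ if $\iota=1$, and $\eta_j^*=\bar\eta_j$ if
$\iota=2$. Throughout this section
\[
 \delta=\eps^\iota T^C,\qquad \kappa=\eps^{5\iota/16},
\]
where the exponent $C$ may grow from line to line. Thus $|\eta_j-\eta_j^*|\le\delta$
on $[t,t_2]$, and $\delta/\kappa\ll\kappa^2$.

Let $\chi(s)$ rise smoothly from $0$ to $1$ on $[t_1-1,t_1]$. For $\lambda\in[0,1]$,
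\emph{system $\lambda$} is obtained by two changes. First, for $j\in S$ we replace
$\eta_j$ in~\eqref{eq:polar} by $\eta_j+\lambda\chi(s)(\eta_j^*-\eta_j)$. Second, at
time $t_1$ we add a kick $\lambda b$ to $(q_j,\theta_j)_{j\in S}$. The components of
$b$ are independent copies of $\eps^K$ times a fixed random variable with a smooth,
compactly supported density.

System $0$ is the true one. In system $1$, given the state just before the kick, the
particles in $S$ follow independent paths of the one-particle system with constant
fields $\eta_j^*$.

\begin{lemma}\label{lem:comp}
On each admissible atom, systems $0$ and $1$, both started from $\bP$ restricted to
the atom, can be coupled so that the following holds outside an exceptional event.
Both trajectories are $\kappa/2$-regular on $[t,t_2]$, and the particles in $S$ hit
the same scatterers during this interval, with collision times, points and angles
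within $\delta$ of each other. The total probability of the exceptional events, over
all admissible atoms, is at most $\kappa^2T^C$.
\end{lemma}

\begin{proof}
Discard the trajectories which are not $\kappa$-regular on
$[\max(0,t-T^6),t_2]$, and those for which some $(x_k,P_k)$, $k\le t$, is within
$\eps^{K+10}$ of a wall of the grid. They have total probability at most $\kappa^2T^C$.

Let $k_0=0$ in case (A1) and $k_0=t-\Theta/3$ in case (A2). In regime I put $V=P$.
In regime II, Lemma~\ref{lem:past}(a) provides a linear functional $\mathfrak l$,
depending only on the atom, such that $\cQ\ge M^{-1}|\zeta|^2$ on
$V_{k_0}=P_{k_0}\cap\ker\mathfrak l$ and $\mathfrak l|P_{k_0}$ has norm close to $1$.
Let $V_s$ be the forward image of $V_{k_0}$.

Fix $b$. As $\lambda$ increases from $0$ to $1$, we change the initial angles
$\theta_1(0),\dots,\theta_N(0)$ so as to keep fixed the $N$ quantities
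\begin{equation}\label{eq:fixed}
 \theta_j(t_2),\ j\in S,\qquad\text{and, in regime II,}\quad\mathfrak l(x_{k_0}).
\end{equation}
The estimates in Steps 1 and 2 hold as long as the trajectory stays in the atom and
remains $\kappa/2$-regular near the window. They also show that it does so, and hence
that the deformation continues up to $\lambda=1$.

\smallskip\noindent\emph{Step 1: size of the deformation.}
Let $\zeta=dx/d\lambda$, and define $\varphi_j$ using $\dot\theta_j$ in system
$\lambda$. Then $\zeta$ lies in $P$ up to time $k_0$, and in $V$ on $[k_0,t_1-1]$.
Afterwards it obeys~\eqref{eq:jac} and~\eqref{eq:coll} with three changes:
\begin{itemize}
\item extra linear terms $O(\delta)(\|\zeta\|+|g|)$ in $\dot\psi_j$ and $\dot\tau_j$;
\item a forcing term $O(\delta)$ in $\dot\psi_j$;
\item a jump $O(M\eps^K)(1+\|\zeta\|)$ at time $t_1$.
\end{itemize}
For the first of these, note that $\dot\ell_j(\eta_j-\eta_j^*)$ has size $O(\delta)$
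and derivatives $O(\eps T^C)$ in $u_j$ and $|u|$, whereas $\delta u_j$ and $\delta|u|$
are $O(\eps T^C)(\|\zeta\|+|g|)$.

In regime II, particle $1$ has at most one collision in $[t-T^6,t_2]$, with normal
velocity at least $\kappa/2$. So $m\ge\kappa T^{-C}$ on $[t,t_2]$, and $m=1$ there
before that collision. Thus in both regimes the extra linear terms are
$O(\delta/\kappa)\|\zeta\|$, and they do not affect~\eqref{eq:Q}.

We have $\cQ(\zeta(k_0))\ge0$. At time $t_2$ we have $\varphi_j=-\tau_j\dot\theta_j$
for $j\in S$, so $\cQ(\zeta(t_2))\le0$. Integrate~\eqref{eq:Q} with $\gamma=T^{-1}$
before $t_1$ and $\gamma=T^{-4}$ after $t_1$, and use the Cauchy--Schwarz inequality
on the forcing term. The jump is absorbed, because
$\|\zeta(t_1-0)\|^2\le M\int_{t_1-1}^{t_1}\|\zeta\|^2$. We obtain
\begin{equation}\label{eq:energy}
 \int_{k_0}^{t_1}e^{2(t_1-s)/T}\|\zeta\|^2ds+\int_{t_1}^{t_2}\|\zeta\|^2ds\le\delta^2 .
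\end{equation}
Without forcing the same argument gives $\zeta=0$. So the Jacobian $\cJ_\lambda$
of~\eqref{eq:fixed} with respect to the initial angles does not vanish, and the
deformation is the solution of an ordinary differential equation in $\lambda$.

Each $\varphi_j$ is almost constant during a flight, a complete flight lasts at least
time $c$, and on the last flight $\varphi_j$ is controlled by the final condition.
The sizes of $\xi_j$ and $z$ do not increase at collisions. So~\eqref{eq:energy} gives
$\|\zeta\|\le\delta$ at all times in $[t,t_2]$.

At a collision of $j\in S$ we have $\cR|\xi_j|\le|\varphi_j^-|+|\varphi_j^+|$, and the
collision point moves at rate $|\xi_j|/\cos\phi$. Hence its time, point and angle all
move at rate at most $\delta$. In regime II, the path and the collision of particle
$1$ move at rate at most $\delta/\kappa$. Since $\delta/\kappa\ll\kappa^2$, regularity
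persists.

\smallskip\noindent\emph{Step 2: the past.}
By~\eqref{eq:energy} and Lemma~\ref{lem:past},
\[
 |\zeta(k)|\le Me^{-(t_1-k)/T}\quad(k_0\le k<t_1),\qquad
 |\zeta(k)|\le Me^{H-\Theta/(3T)}\quad(k<k_0).
\]
Differentiating the recursion $P_{k+1}=d\Phi^1(x_k)P_k$ gives, for $l\le t$,
\[
 |dP_l/d\lambda|\le M\sum_{k\le l}B_{kl}|\zeta(k)|\le Me^{-T}.
\]
Here we used $B_{kl}\le e^{2H}$ for $k<k_0$ and Lemma~\ref{lem:past}(c) for
$k\ge k_0$, or $B_{kl}\le M$ in case (A1). Since $T$ is a negative power of $\eps$,
the trajectory stays in its atom.

The same computation applies to $V$, for which the analogue of $B_{kl}$ is at most
$M$ by Lemma~\ref{lem:cones}. It shows that $|dV_l/d\lambda|\le Me^{-T/2}$ for
$k_0\le l\le t':=t+T^2/2$.

\smallskip\noindent\emph{Step 3: the Jacobian.}
Use $\psi=(\psi_j)_{j\in S}$ as coordinates on $V_s$. Then $|\cJ_\lambda|$ is the
product of
\begin{itemize}
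\item the volume expansion from the initial angles to $P_{k_0}$;
\item in regime II, the norm of $\mathfrak l|P_{k_0}$;
\item the volume expansion from $V_{k_0}$ to $\psi(t')$;
\item $\cJ'=|\det(\partial(\theta_j(t_2))_{j\in S}/\partial\psi(t'))|$, computed on $V$.
\end{itemize}
By Step 2, the logarithms of the first three factors change by at most $Me^{-T/2}$.

To compute $\cJ'$ we ignore the signs in~\eqref{eq:coll}. Define $\sigma_j$ by
$\sigma_j(t)=0$, by $\dot\sigma_j=|u|^{-2}$ during flights, and by
$\sigma_j\mapsto\sigma_j/(1+u_j\cR\sigma_j)$ at the collisions of $j$. Consider an
unforced solution lying in $V$. It satisfies
\[
 |\dot\psi|\le(\delta/\kappa)\|\zeta\|,\qquad
 |\dot\tau_j|\le(\eps T^C/\kappa)\|\zeta\|,\qquad
 \int_t^s\|\zeta\|^2\le T^C|\psi(s)|^2,
\]
the last by~\eqref{eq:int}. The quantity $\xi_j-\sigma_j\psi_j$ has derivative
$-\sigma_j\dot\psi_j$, and at a collision of $j$ it is divided by $1+u_j\cR\sigma_j$.
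For $s\ge t'$, the vector $\zeta(t)$ is negligible compared with $\psi(s)$, by
Lemma~\ref{lem:cones}(a). Hence on $V_s$, for $t'\le s\le t_2$,
\[
 \xi_j=\sigma_j\psi_j+O(\delta/\kappa)|\psi|,\qquad \tau_j=O(\eps T^C/\kappa)|\psi| .
\]

During flights, $\log\det\psi$ changes at rate $O(\delta/\kappa)$. A collision of $j$
multiplies $\det\psi$ by $1+u_j\cR\,\partial\xi_j/\partial\psi_j$, and $\sigma_j\ge c$
just before it. At the end, $\delta\theta_j=\psi_j/u_j+\tau_j\dot\theta_j$. Therefore
\[
 \log\cJ'=\sum_{\text{collisions}}\log(1+u_j\cR\sigma_j)
 -\sum_{j\in S}\log u_j(t_2)+O(\delta/\kappa),
\]
where the first sum is over the collisions of particles $j\in S$ in $[t',t_2]$.

The collision rule for $\sigma_j$ is $1$-Lipschitz in $\sigma_j$ and in $1/(u_j\cR)$.
So by Step 1, the values of $\sigma_j$ before corresponding collisions differ by
$O(\delta)$ between $\lambda=0$ and $\lambda=1$. Since $\cos\phi\ge c\kappa$, the
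values of $\log\cR$ differ by $O(\delta/\kappa)$. We conclude that
$\cJ_0/\cJ_1=1+O(\delta/\kappa)$.

\smallskip\noindent\emph{Step 4: the coupling.}
For each $b$, the deformation maps the retained part of the atom into the atom. It is
one-to-one by uniqueness for ordinary differential equations. It preserves $q(0)$ and
$u(0)$, so its Jacobian is $\cJ_0/\cJ_1$. The image of $\bP$ is therefore at most
$1+O(\delta/\kappa)$ times $\bP$ on the atom. Match each retained point with its
image, after removing a fraction $O(\delta/\kappa)$ of the mass, and couple the
remaining mass arbitrarily.
\end{proof}

\subsection{Completion of the proof of Lemma~\ref{lem:avg}}

We use three known facts about one particle. Below, $\varrho$ is a Lipschitz
probability density with respect to $\nu$, and $\|\varrho\|$ is its Lipschitz norm.
\begin{itemize}
\item[(F1)] For small $\eta$, the collision map $F_\eta$ in the field $\eta$ has an SRB
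 measure $\nu_\eta$. If $f$ is the length of a flight or its displacement along $e$,
 then $|\nu(\varrho\,f\circ F_\eta^k)-\nu_\eta(f)|\le C\|\varrho\|e^{-ck}$, uniformly
 in $\eta$. The current $J(\eta)$ is the mean displacement divided by the mean length.
 See~\cite{Ch08}, and also~\cite{DZ,CZZ}.
\item[(F2)] For $\eta=0$ and $0\le k\le l$, the quantity
 $\nu(\varrho\cdot\Delta\circ F^k\cdot\Delta\circ F^l)$ is $O(\|\varrho\|e^{-c(l-k)})$,
 and it equals $\nu(\Delta\cdot\Delta\circ F^{l-k})+O(\|\varrho\|e^{-ck})$. These are
 cases of the multiple correlation bounds in~\cite[Chapter~7]{CM}.
\item[(F3)] For $\eta=0$, the billiard flow has exponential decay of correlations for
 H\"older functions on $\cD\times S^1$ \cite[Corollary~1.3]{BDL}.
\end{itemize}

By Lemma~\ref{lem:comp}, we may compute the conditional means in system $1$, with a
total error $\eps^{5\iota/8}T^C$. Condition on its history up to just before the
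kick. By regularity, the next collision of each particle $j\in S$ then has a density
with Lipschitz norm at most $\eps^{-CK}$. The flights in $I_j(t)$ are bounded in
number. Their indices are known, and they come at least $T^3/2$ collisions after the
kick. Call an error \emph{negligible} if it is $O(\eps^{-CK}e^{-cT})$.

Take $\iota=2$. By (F1), the conditional mean of $Z_j(t)$ is negligible. This gives
the first bound.

Take $\iota=1$. Each flight of $I_j(t)$ now has negligible mean displacement, so the
known quantity $y_i(t_1)-y_i(t)$ may be dropped from $Z_{ij}(t)$.

If $i=j$, then up to another known quantity the flight with index $l$ contributes
$\Delta_l(\sum_{k<l}\Delta_k+\Delta_l/2)$, where $\Delta_k$ is the $k$-th displacement
after the kick. Apply the first part of (F2) for $k<l/2$ and the second for
$k\ge l/2$. The mean is $D\bar\ell$ up to a negligible error, and this cancels the
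mean of $D\int d\ell_j$ over that flight.

If $i\ne j$, the distances travelled by particles $i$ and $j$ after $t_1$ are in a
known fixed ratio, up to an error $\eps T^C$. Condition also on the path of $j$.
By (F3), applied to $\cos\theta$, the mean displacement of particle $i$ over any
distance larger than $T$ equals one and the same constant $O(T)$, up to a negligible
error. So the mean of $Z_{ij}(t)$ is $O(\eps T^C)$. This gives the second bound. \qed

\section{Passage through low speeds}
\label{sec:low}

In this section we prove Lemma~\ref{lem:good}. Condition (G1) fails with probability
$O(\rho)$. Condition (G4) fails with probability $O(\rho_0^{1/2})$,
by~\eqref{eq:apriori} and Markov's inequality. It remains to treat (G3) and (G5).

\subsection{Crossings are slow}
\label{sec:G3}

Fix $r\in\{\rho_0,\rho,5\rho\}$. For $1\le d\le\Theta_r$, let $p(d)$ be the
probability that $v_*(0)\ge r$ and that $v_*$ changes by $r/2$ within time $2d$.
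Until such a change occurs, and as long as the trajectory is $\eps^3$-regular, the
atoms are of type (A1) for regime I$_{r/4}$. By~\eqref{eq:polar},
\[
 u_j(k)-u_j(0)=\eps\sum_{t<k}\frac{Z_j(t)}{\dot\ell_j(t)}+O(\eps^2T^Ck+\eps T^C).
\]
Replacing $Z_j$ by~\eqref{eq:Ztilde} costs $\eps^{2.1}T^Cd$ in $L^1$. The resulting sum
splits, according to $t$ modulo $T^4$, into $T^4$ martingales with increments at most
$\eps T^C$.

These exponents $C$ do not depend on $C_0$, and $\eps^2d\le r^{C_0}$. We now fix $C_0$
so large that the $O(\cdot)$ term is $o(r)$ and that, by Azuma's inequality, the
martingales contribute $o(r)$ outside an event of probability $\eps^{10}$. Markov's
inequality then gives $p(d)\le\eps^{2.05}d$.

A crossing whose duration lies in $[d,2d]$ contains a multiple of $d$. From that time,
$v_*$ changes by $r/2$ within time $2d$, either forwards or backwards. By invariance
and reversibility, (G3) fails before (G2) does with probability at most
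$C\sum_d(t_{\max}/d)\,p(d)$, where $d$ runs over powers of two. This tends to zero.

\subsection{The fast particles fluctuate}

\begin{lemma}\label{lem:fluct}
Let $s$ be an integer, and consider the atoms in $G_s$ with $v_*(s)\le3\rho_0$, the
slow particle being labelled $1$. Let a unit vector $(\alpha_j)_{j\ge2}$, a number
$\mathsf c$, a time $s_*$ and a function $h$ on $[s,s_*]$ be $\cF_s$-measurable.
Suppose that $\max|h|=1$, and that $[s,s_*]$ consists of at most $\log(1/\eps)$
intervals, with lengths between $\rho^{-1}$ and $\rho_0^{-2}$, on each of which $h$ is
affine. Then, outside a union of atoms of probability $\eps^{1/4}$, with conditional
probability at least $\rho_0^5$ either the trajectory is not in $G_{s_*}$ or
\[
 \Bigl|\int_s^{s_*}h\sum_{j\ge2}\alpha_j\,dy_j-\mathsf c\Bigr|\ge1 .
\]
\end{lemma}

\begin{proof}
We use regime II. Write $y=\sum_{j\ge2}\alpha_jy_j$ and
$\Gamma(t)=\int_s^th\,dy-\mathsf c$, stopped when $G_t$ fails. The integral is at most
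$B=C\rho_0^{-2}\log(1/\eps)$. So we may assume that $|\Gamma|\le3B$, and also that
$G_{s_*}$ has conditional probability at least $1/2$.

We have $d\Gamma^2=2\Gamma h\,dy$. On $I_j(k)$,
\[
 \Gamma h=\Gamma(k)h(k)+h(k)^2(y-y(k))+O\bigl(o_k(|\Gamma(k)|+T^4)\bigr),
\]
where $o_k$ is the oscillation of $h$ on $[k,k+T^4]$. Note that $\sum_ko_k\le T^5$.
The terms involving $Z_j$ and $Z_{ij}$ are estimated by Lemma~\ref{lem:avg}. Outside
a union of atoms of probability $\eps^{1/4}$, their conditional means sum in absolute
value to at most $1$. Hence, with $\Sigma^2=\max_t\bE(\Gamma(t)^2\mid\cF_s)$,
\[
 \bE(\Gamma(t)^2\mid\cF_s)=\mathsf c^2
 +2D\,\bE\Bigl(\int_s^th^2\sum_{j\ge2}\alpha_j^2\,d\ell_j\Bigm|\cF_s\Bigr)
 +O(T^5\Sigma+T^9),
\]
where the integral is also stopped. The main terms increase with $t$, and at $t=s_*$
they are at least $c/\rho\gg T^{10}$. So the error is small compared with their final
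value, and $\bE(\Gamma(s_*)^2\mid\cF_s)\ge2$. Since $|\Gamma|\le3B$, the event
$|\Gamma(s_*)|\ge1$ has conditional probability at least $(3B)^{-2}\ge\rho_0^5$.
\end{proof}

\subsection{Recovery of the unstable cone}

In this subsection, $T$, $z$, $\|\cdot\|$ and the cones refer to regime I$_{\rho_0/2}$
unless stated otherwise. We write $T'$ for the time scale of regime II.

Partition $[0,t_{\max}]$ into intervals of length $\Theta_{\rho_0}/3$. There are
$O(T^{C_0/2})$ of them. Suppose that (G5) is the first condition to fail. The unstable
cone is invariant while $v_*\ge\rho_0$, so $v_*$ has earlier been below $\rho_0$.
By (G3), its subsequent crossing of $[\rho_0,2\rho_0]$ contains an interval $I$ of the
partition. So the following event occurs:
\begin{equation}\label{eq:fail}
\parbox{0.85\textwidth}{the trajectory is good through $I$, on $I$ we have
$\rho_0\le v_1\le2\rho_0$, and some solution $\zeta\in P$ has $\cQ(\zeta)<0$
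throughout $I$.}
\end{equation}
Here the slow particle is labelled $1$. It suffices to show that, for a given $I$, this
has probability $O(T^{-C_0})$.

According to the sign of $\cQ^-(\zeta)$ at the midpoint of $I$, one of two cases occurs.
In the \emph{contracting case}, $\zeta$ is in the stable cone throughout the first
half of $I$. In the \emph{neutral case}, $\zeta$ is in neither cone throughout the
second half. We bound the probability of each case by testing it in many rounds.

\paragraph{Rounds.}
In the middle third of the relevant half of $I$, mark $n_1=\rho_0^{-6}$ times spaced by
$\eps^{-1}T^{-C_1}$, where $C_1$ is a large constant. Each marked time starts a
\emph{round}, at the first later integer $s$ at which particle $1$ has travelled between
$\ell_{\min}/3$ and $\ell_{\min}/2$ since its last collision. The delay is
$O(T^{1/2})$.

Put $\vartheta=T^{-C_0-1}$. The round is \emph{clean} if its atom of $\cF_s$ contains a
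point from which the straight billiard path of particle $1$ has the following
properties. Initially $|\sin\theta_1|\ge\vartheta$. During the first $\log(1/\eps)$
flights, all collisions have $\cos\phi\ge\vartheta$, and no scatterer is missed by less
than $\vartheta$. By~\eqref{eq:apriori} and the invariance of Liouville measure for the
billiard, a round fails to be clean with probability
$O(\vartheta T^{1/2}\log(1/\eps))$. So outside an event of probability $O(T^{-C_0})$,
at least three quarters of the rounds are clean.

In a clean round, fix such a straight path and run it at the constant speed
$\dot\ell_1(s)$. Let $\Xi^+$ be its Jacobi field with initial value $0$ and initial
derivative $1$, derivatives being taken with respect to length. Put $\Lambda=T^{C_2}$,
with $C_2$ to be chosen. Let $s_*$ be the first time at which the path is at the
midpoint of a flight and $|\Xi^+|\ge\Lambda$. Since $\Xi^+$ grows geometrically and
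$\beta$ is small, this happens within $\log(1/\eps)$ flights. At that time $\Xi^+$ and
its derivative have the same sign and are both between $c\Lambda$ and
$C\Lambda/\vartheta$ in size.

Let $\Xi^-$ be the Jacobi field equal to $1$ at time $s$ and to $0$ at time $s_*$.
Its absolute value decreases and its initial derivative is $O(1)$. By constancy of the
Wronskian, its final derivative is $O(1/\Lambda)$. Put
\[
 h=\Xi^-\sin\theta
\]
along the straight path. This function is $\cF_s$-measurable and piecewise affine as
in Lemma~\ref{lem:fluct}, and $\vartheta\le\max|h|\le1$.

On $[s,s_*]$, the true motion of particle $1$ is an $O(\eps T^C)$ perturbation of the
straight one. Along the straight path, the derivative between any two flights and the
second derivatives of single collisions are bounded by powers of $T$. So the true path
follows the straight one to within $\eps^{1/2}$. The same holds for solutions
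of~\eqref{eq:jac} for $\hat\zeta_1$ with bounded initial data and
$\dot\psi_1=O(\eps T^C)$, compared with the straight Jacobi fields. In both
comparisons we exclude a set of times of measure $\eps^{1/2}$ around the collisions.
These errors are much smaller than $1/\Lambda$. In the estimates $O(T^C/\Lambda)$
below, $C$ does not depend on $C_2$.

\paragraph{The vector $\zeta$ is known in advance.}
The solution $\zeta$ in~\eqref{eq:fail} depends on the future, but only slightly.
Particle $1$ has no collision in $[s-T'^2,s]$, and there the norms of the two regimes
agree up to a factor $T^C$. By Lemma~\ref{lem:past}(a), $P$ contains an
$(N-1)$-plane $V$ which lies in the unstable cone of regime II throughout this
interval. So the vectors in $P_s$ with $\varphi_j=0$ for all $j\ge2$ form a line, which
is determined by $\cF_s$ up to $M\eps^K$.

Write $\zeta(s)=\zeta^0+\zeta'$, with $\zeta^0$ on this line and $\zeta'\in V_s$.
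The vector $\zeta'$ decays backwards, by~\eqref{eq:int} and Lemma~\ref{lem:cones}(a) in
regime II. Integrating the first two equations of~\eqref{eq:jac} for $i=1$ over
$[s-T'^2,s]$, we get
\begin{equation}\label{eq:known}
 \|\zeta'\|\le T^C\max_{j\ge2}|\varphi_j(s)|,\qquad
 |\hat\zeta'_1|\le\eps^2T^C\|\zeta'\| .
\end{equation}

We also need a consequence of~\eqref{eq:Qj} and~\eqref{eq:jac}. If a weight
$\mathsf w>0$ satisfies $|\dot{\mathsf w}|\le c\,\dot\ell_j\mathsf w$ with $c$ small,
then integrating $\frac d{dt}(\mathsf wQ_j)$ gives
\begin{equation}\label{eq:green}
 \int\mathsf w|\hat\zeta_j|^2\le\eps^4T^C\int\mathsf w\|\zeta\|^2
 +T^C\sum_{\text{endpoints}}\mathsf w\|\zeta\|^2 .
\end{equation}
As in Section~\ref{sec:comp}, such integral bounds give pointwise ones.

\paragraph{The neutral case.}
By~\eqref{eq:int}, Lemma~\ref{lem:cones}(b) and their reversed versions, $\zeta$ grows
at rate at most $1/T$ in both time directions. Use~\eqref{eq:green} with the weight
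$e^{-3|t-t_0|/T}$, where $t_0$ is any time in the middle third. The endpoint terms are
negligible. So throughout the rounds
\begin{equation}\label{eq:slaved}
 |\hat\zeta_j|\le\eps^2T^C|z|\quad(1\le j\le N),\qquad |\dot z|\le\eps T^C|z| .
\end{equation}

Put $\alpha_j=\tau_j-\tau_1$. Call a round \emph{usable} if the vector $\zeta^0$
satisfies $|\alpha|\ge T^{-C_1-1}|z|$. By~\eqref{eq:known} and~\eqref{eq:slaved},
$\zeta^0$ and $\zeta(s)$ agree up to a relative error $\eps^2T^C$.

Of any two consecutive rounds, at least one is usable. To see this, suppose the first
is not, and normalize $|z(s)|=1$. By~\eqref{eq:cons}, $|\tau|\le C|\alpha|$, so
$|a|\ge1/2$. Since $\sum_ia_i=0$, some $j$ has $|a_j/v_j^2-a_1/v_1^2|\ge c$ at time $s$.
Until the next round, $z$ and $v$ change by $O(T^{C-C_1})$, so by~\eqref{eq:jac}
\[
 \dot\alpha_j=\eps\bigl[(a_j/v_j^2-a_1/v_1^2)(s)+O(T^{C-C_1})\bigr].
\]
For $C_1$ large this gives $|\alpha_j|\ge cT^{-C_1}$ at the next round, as claimed.

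Consider a clean and usable round, with $|z(s)|=1$. Let $(\tilde\xi,\tilde\psi)$ solve
the equations for particle $1$ with $\dot{\tilde\psi}=0$, starting from the initial
data of $\Xi^-$. The Wronskian $\cW=\tilde\xi\psi_1-\tilde\psi\xi_1$ is continuous at
collisions, and $\dot\cW=\tilde\xi\dot\psi_1$. By~\eqref{eq:jac}, \eqref{eq:cons}
and~\eqref{eq:slaved},
\[
 \dot\psi_1=2\eps^2\sin\theta_1\Bigl[\frac{a_1}{v_1^2}-\sum_{j\ge2}\alpha_j\dot y_j\Bigr]
 +O(\eps^4T^C),\qquad |\cW(s_*)|\le\eps^2T^C/\Lambda .
\]
On $[s,s_*]$, both $z$ and $v$ are constant up to $\eps T^C$. Integration gives
\begin{equation}\label{eq:neutral}
 \int_s^{s_*}h\sum_{j\ge2}\alpha_j(s)\,dy_j
 =\frac{a_1(s)}{v_1(s)^2}\int_s^{s_*}h\,dt+\frac{\cW(s)}{2\eps^2}+O(T^C/\Lambda).
\end{equation}
By~\eqref{eq:known}, replacing $\zeta(s)$ by $\zeta^0$ changes $z$ by $O(\eps^2T^C)$
and $\cW(s)$ by $O(\eps^4T^C)$. So~\eqref{eq:neutral} remains true with $\alpha$, $a_1$
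and $\cW$ computed from $\zeta^0$.

\paragraph{The contracting case.}
Here we call every round usable. Consider a clean one, and normalize
$\|\zeta(s)\|=1$. By the reversed~\eqref{eq:int} and Lemma~\ref{lem:cones}(a), $\zeta$
decays forwards at rate $1/T$ up to the midpoint of $I$, where it is negligible.
Integrating~\eqref{eq:jac} back from there gives $|z|\le\eps T^C$ after time $s$.

By Lemma~\ref{lem:past}(b), $\zeta$ is outside the stable cone of regime II. So on
$[s-T'^2,s]$ it grows backwards at rate at most $1/T'$. For $j\ge2$,
apply~\eqref{eq:green} with the weight equal to $e^{-c(s-t)}$ on $[s-T'^2,s]$ and to
$1$ afterwards. This gives $|\hat\zeta_j|\le\eps^2T^C$ at time $s$ and later.
Hence~\eqref{eq:jac} becomes
\begin{equation}\label{eq:a1}
 \dot a_1=2\eps\,\xi_1\sin\theta_1\sum_{j\ge2}\dot y_j+O(\eps^2T^C).
\end{equation}

Since $\zeta$ is in the stable cone, $\xi_1\varphi_1\le\eps$ at time $s_*$. The
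Wronskian of $\hat\zeta_1$ with $\Xi^+$ is $O(1)$, while $\Xi^+$ and its derivative
have the same sign and are at least $c\Lambda$ in size. So
$\|\zeta(s_*)\|\le C/\Lambda$. Expanding $\hat\zeta_1$ in terms of $\Xi^-$ and $\Xi^+$,
we find that
\[
 \xi_1=\xi_1(s)\,\Xi^-+O(1/\Lambda)\quad\text{on }[s,s_*],\qquad |\xi_1(s)|\ge c .
\]
By the reversed~\eqref{eq:int}, the integral of $\|\zeta\|$ from $s_*$ to the midpoint
of $I$ is $O(T^C/\Lambda)$. So~\eqref{eq:jac} gives $|a_1(s_*)|\le\eps T^C/\Lambda$.
Integrating~\eqref{eq:a1}, we obtain
\begin{equation}\label{eq:contr}
 \int_s^{s_*}h\sum_{j\ge2}dy_j=-\frac{a_1(s)}{2\eps\,\xi_1(s)}+O(T^C/\Lambda).
\end{equation}
By~\eqref{eq:known}, this too remains true with the right side computed from $\zeta^0$.

\paragraph{Conclusion.}
The relations~\eqref{eq:neutral} and~\eqref{eq:contr} have the same form. In each
clean and usable round, the case under consideration implies that
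\begin{equation}\label{eq:coincidence}
 \Bigl|\int_s^{s_*}h\sum_{j\ge2}\alpha_j\,dy_j-\mathsf c\Bigr|\le T^C/\Lambda,
\end{equation}
where $h$, $\alpha$ and $\mathsf c$ are $\cF_s$-measurable and
$|\alpha|\max|h|\ge T^{-C_1-1}\vartheta$. Choose $C_2$ so that the right side is at
most $\frac14|\alpha|\max|h|$.

Apply Lemma~\ref{lem:fluct} after dividing by $|\alpha|\max|h|$. Given the past, each
clean and usable round has probability at least $\rho_0^5$ of
contradicting~\eqref{eq:coincidence} or the goodness of the trajectory. The gap between
$1/4$ and $1$ lets us read this outcome from the filtration before the next round
starts. The exceptional atoms, summed over all rounds and their possible starting
times, have probability at most $\eps^{1/4}T^C$.

Outside an event of probability $O(T^{-C_0})$, the event~\eqref{eq:fail} forces at
least $n_1/5$ rounds to be clean and usable. Its probability is therefore at most
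\[
 2(1-\rho_0^5)^{n_1/5}+\eps^{1/4}T^C+O(T^{-C_0})=O(T^{-C_0}).
\]
This proves Lemma~\ref{lem:good}, and with it Theorem~\ref{thm:main}. \qed

\section{The steady state}
\label{sec:ness}

The table enters the limit only through $D$, which sets the time scale. This explains
the universality observed in~\cite{BCKL1}. It is computed there that, when the energy
per particle is fixed and $N\to\infty$, the one-particle velocity density under $\pi$
tends to $C\exp(-c|p|^3)$.

Theorem~\ref{thm:pi} takes the limit $\eps\to0$ first. The conjecture
in~\cite{BCKL1} also concerns the opposite order of limits, that is, steady states at a
fixed small field. We do not prove that statement. The bound~\eqref{eq:apriori} is
useful only while $|w|$ stays bounded, and we have no substitute for it on time
scales much longer than $\eps^{-2}$.

\appendix

\section{The limiting diffusion}
\label{sec:app}

\paragraph{Existence and uniqueness.}
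In the clock $ds=\frac92D|u|^3dt$, equation~\eqref{eq:X} becomes
\[
 dX_j=2\sqrt{X_j}\,dW_j+\tfrac43\bigl(1+u_j^2/|u|^2\bigr)\,ds .
\]
The last part of the drift, divided by $2\sqrt{X_j}$, is $\frac23u_j^{1/2}|u|^{-2}$,
which is bounded away from $X=0$. By Girsanov's theorem, the solution exists and is
unique in law until it leaves a compact set not containing $0$. Up to that time its
law is equivalent to that of $N$ independent squared Bessel processes of dimension
$4/3$.

Each of these processes hits zero, but spends no time there. The sum of any two has
dimension $8/3$, so two coordinates never vanish together. Finally,~\eqref{eq:X} is
homogeneous of degree one, so $\log\sum_jX_j$ has bounded coefficients in the original
time. Hence the solution is global, and $X/\sum_jX_j$ is a Markov process on the
simplex.

The martingale problem for this last process is well posed. Indeed, any solution lifts
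to a solution of~\eqref{eq:X} by solving the linear equation for $\sum_jX_j$, whose
noise is orthogonal to that of $X/\sum_jX_j$.

\paragraph{Proof of Theorem~\ref{thm:pi}.}
Let $\varrho(u)=(\sum_iu_i^3)^{-(2N-1)/3}$, and let $f$ be a smooth function of
$X/\sum_jX_j$. Then $\sum_ju_j\partial_jf=0$, and therefore
\[
 \varrho\,\Bigl(\prod_iu_i\Bigr)\cL f
 =D\sum_j\partial_j\Bigl(\varrho\,|u|^2\,\partial_jf\prod_{i\ne j}u_i\Bigr).
\]
The vector field on the right is homogeneous of degree $1-N$, and its normal component
vanishes on the faces $u_j=0$. So its divergence has integral zero over
$\{1\le|u|\le2\}$. By homogeneity, $\int\cL f\,d\pi=0$. Echeverr\'ia's theorem
\cite[Theorem~4.9.17]{EK} shows that $\pi$ is invariant for $v^0$.

In the interior, $v^0$ is an elliptic diffusion with smooth coefficients, and it spends
no time on the boundary. So from any starting point, its transition probability at
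time $1$ has an absolutely continuous part with positive density in the interior. In
particular no two of these probabilities are mutually singular. By the version of
Doob's theorem in~\cite{KuS}, the law of $v^0(t)$ converges to $\pi$ in total variation
for $\pi$-almost every starting point. Since $v(0)$ has an absolutely continuous law,
Theorem~\ref{thm:pi} follows from Theorem~\ref{thm:main}. \qed

\end{document}
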